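\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\HH{\mathbb H}
\def\Hbar{\overline{\mathbb H}{}^n}
\def\Cone{\mathcal C}
\def\Cbar{\overline{\mathcal C}}
\def\LC{\mathcal L}
\def\Pcal{\mathcal P}
\def\Hcal{\mathcal H}
\def\conv{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cyc}{\langle g\rangle}
\newcommand{\claim}[1]{\par\medskip\noindent$\bullet$ #1\par}

\begin{document}
\title[A twisted Epstein-Penner construction]{A twisted Epstein-Penner construction and ideal triangulations of hyperbolic manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We twist the convex hull construction of Epstein and Penner by a cohomology class so that it applies to closed manifolds. As a result, every closed hyperbolic $3$-manifold has a finite cover with a positive spun ideal triangulation. Futer, Hamilton and Hoffman conjectured that every cusped hyperbolic $3$-manifold has infinitely many geometric ideal triangulations. A second twist proves this for all orientable manifolds with more than one cusp.
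\end{abstract}
\maketitle

Since the work of Thurston \cite{T}, the standard way to describe a hyperbolic $3$-manifold has been to glue it together from ideal tetrahedra. When the manifold is closed, the tetrahedra fill the complement of a geodesic link, and their tips spin around that link. It is a basic problem to decide when this can be done with no tetrahedron flat or negatively oriented. We show that every closed hyperbolic $3$-manifold has such a \emph{positive spun triangulation} after passing to a finite cover, and that the link may be taken to be a single lift of any prescribed closed geodesic, see Theorem \ref{virtual}. We also show that an orientable hyperbolic $3$-manifold of finite volume with at least two cusps has infinitely many geometric ideal triangulations, with no need for a cover, see Theorem \ref{infinite}.

A cusped manifold is a union of ideal polyhedra by Epstein and Penner \cite{EP}. Luo, Schleimer and Tillmann \cite{LST} subdivided these into tetrahedra in a finite cover, and Ge \cite{Ge} has recently done so in the manifold itself. Futer, Hamilton and Hoffman \cite[Conjecture 1.1(2)]{FHH} conjectured that there are always infinitely many geometric triangulations, and proved that this is true in some finite cover. Dadd and Duan \cite{DD} had earlier proved it for the figure-eight knot.

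Less was known for closed manifolds. Spinning produces solutions of the gluing equations \cite{LTY}, but does not control the orientations of the tetrahedra. Positive solutions exist for long Dehn fillings of a geometrically triangulated cusped manifold \cite{T}, and have been found by computer in many examples. On the other hand, Futer, Purcell and Schleimer \cite{FPS} prove that the manifold Vol3 has no positive spun triangulation about a shortest or second shortest geodesic, and conjecture that it has none about any geodesic. If they are right, the cover in Theorem \ref{virtual} cannot be avoided, however the geodesic is chosen. To our knowledge, the existence of such a cover, which is the closed counterpart of \cite{LST}, was open.

Our method comes from the paper of Cooper and Long \cite{CL}, where the construction of \cite{EP} is carried out for linear groups that need not preserve a quadratic form. They regard a vector on the lightcone as a function on a hypersurface that is invariant under the \emph{dual} action. Its sublevel sets are horoballs, and separation of these horoballs controls the orbit of the vector. A closed manifold has no cusps, but we may multiply its holonomy by a positive character. For a suitable character, the element represented by a closed geodesic then fixes a vector on the lightcone, just as a parabolic would. The graph of a Lipschitz function takes the place of the Vinberg hypersurface used in \cite{CL}, and neighborhoods of the geodesic take the place of cusps. The orbit is no longer discrete, but its accumulation points are hidden behind points of the orbit, and this is enough.

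Throughout, $M=\HH^n/\Gamma$ is a complete hyperbolic manifold of finite volume and $n\ge3$. An \emph{ideal polytope} is the convex hull in $\HH^n$ of a finite set of at least two points of $\partial\HH^n$. An \emph{ideal cell decomposition} of a $\Gamma$-invariant open set $O\subset\HH^n$ is a collection of ideal polytopes, called \emph{cells}, such that
\begin{itemize}
\item[D1] The collection is $\Gamma$-invariant and consists of finitely many orbits.
\item[D2] Faces of cells are cells, and two cells that meet do so in a common face.
\item[D3] The union of the cells is $O$, and the collection is locally finite in $O$.
\end{itemize}
It is a \emph{triangulation} if the cells are simplices. The stabilizer of a cell of dimension at least $2$ is finite, hence trivial. Thus $O/\Gamma$ is obtained from finitely many ideal $n$-dimensional polytopes by pairing their faces. If $M$ has cusps we take $O=\HH^n$ and require the vertices to be parabolic fixed points. A triangulation is then called a \emph{geometric ideal triangulation} of $M$.

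Now suppose $M$ is closed. A \emph{geodesic link} $L\subset M$ is a non-empty finite union of disjoint oriented simple closed geodesics. An \emph{axis} is a component $A$ of the preimage $\tilde L\subset\HH^n$. It runs from $A^-\in\partial\HH^n$ to $A^+\in\partial\HH^n$, and distinct axes have no common endpoint. A decomposition of $M$ \emph{spun about $L$} is an ideal cell decomposition of $\HH^n\setminus\tilde L$ all of whose vertices have the form $A^+$. For an oriented $3$-manifold, a triangulation of this kind is a positive spun triangulation in the sense of \cite{FPS}: it is an ideal triangulation of $M\setminus L$, the shapes have positive imaginary part, and the metric completion is $M$.

We say that $L$ is \emph{calibrated} if there are a homomorphism $\phi:\Gamma\longrightarrow\RR$ and a function $f:\HH^n\longrightarrow\RR$ such that
\begin{itemize}
\item[F1] $f(\gamma x)=f(x)+\phi(\gamma)$ for all $\gamma\in\Gamma$ and $x\in\HH^n$.
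\item[F2] $f$ is $1$-Lipschitz and increases at unit speed along every axis.
\item[F3] Every point of $\HH^n\setminus\tilde L$ has a neighborhood on which the Lipschitz constant of $f$ is less than $1$.
\end{itemize}
In the language of \cite{Tstretch,GK,DU}, the link is the maximally stretched lamination of the class $\phi\in H^1(M;\RR)$.

\begin{theorem}\label{spun}
Let $L$ be a calibrated geodesic link in a closed hyperbolic $n$-manifold $M$. Then $M$ has an ideal cell decomposition spun about $L$. If $L$ is connected, the decomposition is canonically determined by $L$ and $\phi$.
\end{theorem}

Combined with the subdivision argument of Ge, this gives:

\begin{corollary}\label{spun3}
Let $L$ be a calibrated geodesic link in a closed oriented hyperbolic $3$-manifold $M$. Then $M$ has a positive spun triangulation about $L$.
\end{corollary}

Every closed geodesic in a closed hyperbolic $3$-manifold turns out to have a calibrated lift, and so we obtain:

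\begin{theorem}\label{virtual}
Let $c$ be a closed geodesic in a closed oriented hyperbolic $3$-manifold $M$. Then there are a finite cover $M'\longrightarrow M$ and a simple closed geodesic $L\subset M'$, mapping onto $c$ with degree one, such that $M'$ has a positive spun triangulation about $L$.
\end{theorem}

No Dehn filling is involved, and there is a version in every dimension. We know of no earlier spun triangulations of closed manifolds with $n\ge4$.

\begin{theorem}\label{higher}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, that is, one defined by a quadratic form. Then a finite cover of $M$ has an ideal triangulation spun about a geodesic link.
\end{theorem}

These results use a convex hull that is invariant up to scalars. For cusped manifolds we use one that is invariant up to the addition of linear functions.

\begin{theorem}\label{infinite}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume with at least two cusps. Then $M$ has infinitely many geometric ideal triangulations.
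\end{theorem}

In particular, the conjecture of \cite{FHH} holds for the complement of every hyperbolic link with more than one component. We do not settle it for manifolds with one cusp.

\medskip
Give $\RR^{n+1}$ the form $\ip xy=x_0y_0-x_1y_1-\cdots-x_ny_n$. Let $\Cone$ be the open cone where $\ip xx>0$ and $x_0>0$, and let $\LC=\partial\Cone\setminus0$ be the lightcone. We identify $\HH^n$ with the set of $x\in\Cone$ for which $\ip xx=1$, and write $[p]\in\partial\HH^n$ for the point determined by $p\in\LC$. The function $\log\ip xp$ on $\HH^n$ is a Busemann function. It is $1$-Lipschitz and decreases at unit speed along rays that end at $[p]$. All rays are parameterized by arc length.

From here until the end of the proof of \ref{spun}, $M$ is closed and $L$ is calibrated by $\phi$ and $f$. The \emph{twisted action} of $\Gamma$ on $\RR^{n+1}$ is
$$\gamma_\phi(p)=e^{-\phi(\gamma)}\gamma p.$$
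The dual action is $\gamma_{-\phi}$, and by (F1) it preserves the hypersurface $\{e^{f(x)}x:x\in\HH^n\}$. As in \cite{CL}, we restrict a vector on the lightcone to this hypersurface to obtain a horofunction. It is convenient to take logarithms. For each axis $A$ there is, by (F2), a unique $p_A\in\LC$ with $[p_A]=A^+$ for which the \emph{horofunction}
$$h_A(x)=\log\ip{e^{f(x)}x}{p_A}=f(x)+\log\ip x{p_A}$$
vanishes on $A$. Uniqueness implies $\gamma_\phi(p_A)=p_{\gamma A}$. Thus the set
$$\Pcal=\{p_A: A\text{ is an axis}\}$$
is invariant under the twisted action.

The \emph{defect} of the oriented geodesic segment from $x$ to $x'$ is
$$\Delta(x,x')=d(x,x')-f(x')+f(x)\ge0.$$
It is additive along geodesics, and we define the defect of a ray $r$ to be the limit of $\Delta(r(0),r(t))$ as $t\to\infty$. This quantity is the \emph{slack} used by Farre, Landesberg and Minsky \cite{FLM} to study horocycles in infinite cyclic covers.

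\begin{lemma}\label{defect}
\begin{itemize}
\item[(1)] A ray of finite defect ends at $A^+$ for some axis $A$.
\item[(2)] The defect of the ray from $x$ to $A^+$ is $h_A(x)$. In particular $h_A\ge0$.
\item[(3)] There is $\delta>0$ such that $h_B\ge\delta$ on $A$ whenever $A$ and $B$ are distinct axes.
\end{itemize}
\end{lemma}
\begin{proof}
By (F1), (F3) and compactness of $M$, for every $\epsilon>0$ there is $\delta(\epsilon)>0$ with the following property: a segment of length $\epsilon$ that stays at distance at least $\epsilon$ from $\tilde L$ has defect at least $\delta(\epsilon)$. Also there is $\epsilon_0>0$ such that distinct axes are at least $3\epsilon_0$ apart.

Suppose $r$ has finite defect. If $d(r(t),\tilde L)\ge2\epsilon$ for arbitrarily large $t$, then $r$ contains infinitely many disjoint segments of defect at least $\delta(\epsilon)$, which is impossible. Hence $d(r(t),\tilde L)\to0$, and $r$ is asymptotic to a single axis $A$. If $r$ ended at $A^-$ we would have $f(r(t))=-t+O(1)$, and the defect would be infinite. This proves (1).

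If $r$ runs from $x$ to $A^+$ then $h_A(x)-h_A(r(t))=\Delta(x,r(t))$. The function $h_A$ is Lipschitz and vanishes on $A$, so $h_A(r(t))\to0$. This proves (2).

A ray from a point of $A$ to $B^+$ goes arbitrarily far from $A$. It therefore contains a segment of length $\epsilon_0$ along which the distance to $A$ lies between $\epsilon_0$ and $2\epsilon_0$. So (3) holds with $\delta=\delta(\epsilon_0)$.
\end{proof}

For each axis let $y_A\in\LC$ be the vector with $[y_A]=A^-$ and $\ip{y_A}{p_A}=1$. The next lemma is our substitute for discreteness of the orbit.

\begin{lemma}\label{orbit}
If $A\ne B$ then $\ip{y_A}{p_B}\ge e^\delta$. Every accumulation point of $\Pcal$ in $\RR^{n+1}$ has the form $s\,p_A$ for some axis $A$ and some $s\ge e^\delta$.
\end{lemma}
\begin{proof}
By \ref{defect}(3) we have $\ip x{p_B}\ge e^\delta\ip x{p_A}$ for all $x\in A$. The first statement follows on letting $x$ tend projectively to $A^-$.

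Suppose the axes $B_k$ are distinct and $p_{B_k}\to q$. Fix $x\in\HH^n$. By \ref{defect}(2) we have $\ip xq\ge e^{-f(x)}$, so $q\in\LC$. The rays from $x$ to $B_k^+$ have defects $h_{B_k}(x)$, which are bounded. They converge, uniformly on compact sets, to the ray from $x$ to $[q]$, so that ray has finite defect. By \ref{defect}(1) we have $q=s\,p_A$ for some $A$, and then $s=\lim\ip{y_A}{p_{B_k}}\ge e^\delta$.
\end{proof}

For $y\in\Cone\cup\LC$ define
$$m(y)=\inf_{p\in\Pcal}\ip yp,\qquad \Pcal(y)=\{p\in\Pcal:\ip yp=m(y)\}.$$
In \cite{EP} and \cite{CL}, lightlike supporting hyperplanes are excluded by showing that certain dual orbits accumulate at $0$. Here one such hyperplane survives for each axis.

\begin{lemma}\label{lightlike}
If $y\in\LC$ and $m(y)>0$, then $y$ is a multiple of $y_A$ for some axis $A$.
\end{lemma}
\begin{proof}
For $z\in\HH^n$ and $p\in\LC$ we have $\ip yp\le2\ip zy\ip zp$, as one sees by taking $z=(1,0,\dots,0)$. If $z$ lies on an axis $B$ then $\ip z{p_B}=e^{-f(z)}$, so
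$$m(y)\le2\ip zy e^{-f(z)}.$$
The logarithm of the right side is a Lipschitz function of $z$, and every point of $\HH^n$ is within a bounded distance of $\tilde L$. Hence $f(z)-\log\ip zy$ is bounded above on $\HH^n$. Along a ray $r$ that ends at $[y]$, this says that $t+f(r(t))$ is bounded above. Thus $r$ has finite defect with respect to $-f$, which calibrates $L$ with its orientation reversed. By \ref{defect}(1) we have $[y]=A^-$ for some $A$.
\end{proof}

\begin{proof}[Proof of \ref{spun}]
Let $C$ be the closure of $\conv(\Pcal)+\Cbar$. It is convex and invariant under the twisted action. A non-zero functional $\ip y\cdot$ is bounded below on $C$ exactly when $y\in\Cone\cup\LC$, and then its infimum on $C$ is $m(y)$. Write
$$F(y)=\{z\in C:\ip yz=m(y)\}.$$
The cells will be the radial projections to $\HH^n$ of the sets $F(y)\cap\Cone$ with $y\in\Cone$ and $|\Pcal(y)|\ge2$. We proceed by a sequence of claims.

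\claim{If $y\in\Cone$ then $m(y)>0$, the set $\Pcal(y)$ is finite and non-empty, and there is $\theta>0$ such that $\ip yp\ge(1+\theta)m(y)$ for all $p\in\Pcal\setminus\Pcal(y)$. Moreover $\Pcal(y')\subset\Pcal(y)$ for all $y'$ near $y$.}
Positivity follows from \ref{defect}(2). The set of $p\in\Pcal$ with $\ip yp\le e^{\delta/2}m(y)$ is non-empty and bounded. It is finite, because by \ref{orbit} an accumulation point $q$ would satisfy $\ip yq\ge e^\delta m(y)$. This proves the first sentence. The second holds because $\ip{y'}p/\ip yp\to1$ as $y'\to y$, uniformly in $p\in\LC$.

\claim{If $y\in\Cone$ then $F(y)=\conv\Pcal(y)$. For each axis, $F(y_A)=p_A+\RR_{\ge0}\,y_A$.}
By \ref{orbit} we have $\Pcal(y_A)=\{p_A\}$, and a number $\theta$ as above exists for $y=y_A$ too. So we may treat both cases together. A point $z\in F(y)$ is a limit of points
$$z_k=(1-t_k)a_k+t_kb_k+c_k$$
with $t_k\in[0,1]$, $a_k\in\conv\Pcal(y)$, $b_k\in\conv(\Pcal\setminus\Pcal(y))$ and $c_k\in\Cbar$. Since $\ip y{z_k}\ge(1+\theta t_k)m(y)$, we have $t_k\to0$. Pass to a subsequence with $a_k\to a$. Then $z-a=\lim(t_kb_k+c_k)$ lies in $\Cbar\cap y^\perp$. This set is $0$ if $y\in\Cone$, and is $\RR_{\ge0}\,y_A$ if $y=y_A$. The reverse inclusions are clear.

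\claim{The union of the cells is $\HH^n\setminus\tilde L$.}
Let $x\in\HH^n$. Large multiples of $x$ lie in $C$, and $0\notin C$. Let $\hat x$ be the first point of $C$ on the ray $\RR_{>0}\,x$. If any $F(y)$ meets this ray then it does so at $\hat x$, because $\ip yx>0$.

There is a supporting hyperplane at $\hat x$, so $\hat x\in F(y)$ for some $y\in\Cone\cup\LC$, and $m(y)=\ip y{\hat x}>0$. If $y\in\LC$, then \ref{lightlike} and the previous claim show that $x$ lies on an axis. Hence every $x\notin\tilde L$ lies in a cell. If instead $x\in A$, then $\hat x=p_A+s\,y_A$ with $s>0$. For every $y\in\Cone$ this gives $\ip y{\hat x}>\ip y{p_A}\ge m(y)$, so $x$ lies in no cell.

\claim{The cells satisfy (D1) and (D2).}
By the second claim, the cell determined by $y\in\Cone$ is the ideal polytope whose vertices are the points $A^+$ with $p_A\in\Pcal(y)$. By the first claim, only finitely many sets $\Pcal(y)$ occur as $y$ ranges over a compact subset of $\HH^n$. Since $\Pcal(\gamma y)=\gamma_\phi\Pcal(y)$ and $M$ is compact, (D1) follows.

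A face of the polytope $F(y)$ is the set where some functional $\ip v\cdot$ is least. By the first claim this face is $F(y+\epsilon v)$ for small $\epsilon>0$. The set $F(y)\cap F(y')$ is empty or a face of both polytopes. It projects onto the intersection of the two cells, because both polytopes can meet the ray through $x$ only at $\hat x$. This gives (D2).

\claim{The cells are locally finite in $\HH^n\setminus\tilde L$.}
If not, there are $x_k\to x\notin\tilde L$ and $y_k\in\Cone$ with $\hat x_k\in F(y_k)$ and with the sets $\Pcal(y_k)$ all distinct. Scale the $y_k$ to have Euclidean length $1$. The points $\hat x_k$ are bounded, since a large multiple of $x$ is interior to $C$. After passing to a subsequence, $y_k\to y\in\Cone\cup\LC$, and $\hat x_k$ converges to a point $z\in C$ on the ray through $x$. Taking limits in the supporting inequalities gives $z\in F(y)$. As above, $x\notin\tilde L$ forces $y\in\Cone$. But then $\Pcal(y_k)$ is a subset of the finite set $\Pcal(y)$ for all large $k$, a contradiction.

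\medskip
This establishes (D3). Finally, if $L$ is connected then $\Pcal$ is a single orbit of the twisted action. So $L$ and $\phi$ determine $\Pcal$ up to a scalar, which does not affect the cells.
\end{proof}

We next recall regular subdivisions, see \cite[Chapter 2]{DRS}. A \emph{height} on an ideal polytope $X$ is a function $\eta$, homogeneous of degree one, on the union of the rays of $\LC$ over the vertices of $X$. Let $\Hcal(X)$ be the space of heights modulo restrictions of linear functionals. If $X$ has $v$ vertices then $\dim\Hcal(X)=v-\dim X-1$. A linear functional $\lambda\le\eta$ has a \emph{contact set}, consisting of the vertices where $\lambda=\eta$. The convex hulls of the contact sets form the \emph{regular subdivision} of $X$ determined by $\eta$. It depends only on the class of $\eta$ in $\Hcal(X)$, and is trivial exactly when that class is zero. On a face of $X$ it induces the regular subdivision determined by the restriction of $\eta$.

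The following lemma and its proof are due to Ge \cite[\S3 and \S5]{Ge}. We give the argument because the count will be needed again.

\begin{lemma}[Ge]\label{ge}
When $n=3$, every ideal cell decomposition can be subdivided into a triangulation without adding vertices.
\end{lemma}
\begin{proof}
A \emph{compatible system} is a $\Gamma$-equivariant choice of an element of $\Hcal(X)$ for each $3$-cell $X$, such that the two restrictions to each $2$-cell $F$ agree in $\Hcal(F)$. The group $\Gamma$ acts freely on $2$-cells and $3$-cells, and each $2$-cell has two sides. Subtracting the number of equations from the number of unknowns, we see that the dimension of the space of compatible systems is at least the sum, over orbits of $3$-cells, of the \emph{surplus}
$$\dim\Hcal(X)-\frac12\sum_{F\subset X}\dim\Hcal(F).$$
If $X$ has $n_0$ vertices, $n_1$ edges and $n_2$ faces, then Euler's formula shows that the surplus is
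$$(n_0-4)-\tfrac12(2n_1-3n_2)=\tfrac12(n_2-4).$$
This is non-negative, and is positive unless $X$ is a tetrahedron. So if the decomposition is not a triangulation, there is a non-zero compatible system. Its regular subdivisions fit together to give a strictly finer ideal cell decomposition. Repeat this step. The process ends, because each original cell has only finitely many subdivisions without new vertices.
\end{proof}

\begin{proof}[Proof of \ref{spun3}]
Apply \ref{ge} to the decomposition given by \ref{spun}.
\end{proof}

We now construct calibrated geodesics. The class $\phi$ will be dual to a hypersurface that crosses the geodesic once and has a wide collar elsewhere. The cover comes from a standard combination of Klein's ping-pong argument with subgroup separability, compare \cite{Gitik,Scott}. A subgroup is \emph{separable} if it is an intersection of subgroups of finite index. Write $\Hbar=\HH^n\cup\partial\HH^n$. When $M$ is closed, a quasiconvex subgroup of $\Gamma$ with limit set $\Lambda$ acts properly discontinuously and cocompactly both on $\Hbar\setminus\Lambda$ and on the convex hull of $\Lambda$.

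\begin{lemma}\label{calibrate}
Let $M=\HH^n/\Gamma$ be closed, and assume that every quasiconvex subgroup of $\Gamma$ is separable. Let $1\ne g\in\Gamma$ translate along the geodesic $A$ from $A^-$ to $A^+$. Let $G<\Gamma$ be quasiconvex with limit set $\Lambda$, and assume that
\begin{itemize}
\item[(a)] $\partial\HH^n\setminus\Lambda$ is the disjoint union of $G$-invariant open sets $\Omega^\pm$ with $A^\pm\in\Omega^\pm$,
\item[(b)] $g^k\Lambda\cap\Lambda=\emptyset$ for all $k\ne0$.
\end{itemize}
Then $g$ lies in a subgroup $\Gamma'$ of finite index such that $A/\cyc$ embeds in $\HH^n/\Gamma'$ as a calibrated geodesic.
\end{lemma}
\begin{proof}
Let $\ell$ be the translation length of $g$ and fix $o\in A$. Let $r(x)=d(x,A)$, and let $t(x)$ be the signed distance from $o$ to the point of $A$ nearest $x$. Then $t(gx)=t(x)+\ell$ and $|dt|=1/\cosh r$.

We begin by building a model for $f$. Let $X$ be the convex hull of $\Omega^-\cup\Lambda$ and set
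$$\psi(x)=\min\{\ell,\ d(x,X)/4\}.$$
This function is $G$-invariant and $\frac14$-Lipschitz. It equals $0$ near each point of $\Omega^-$ and $\ell$ near each point of $\Omega^+$. The set of points of $\HH^n$ where $\psi$ is not locally constant is therefore closed in $\Hbar\setminus\Lambda$, and so is compact modulo $G$. Let $U$ be a closed metric neighborhood of the convex hull of $\Lambda$ that contains this set and $o$.

The compact set $U\cup\Lambda$ lies in $\Hbar\setminus\{A^\pm\}$, where $\cyc$ acts properly discontinuously. Hence $U\cap g^kU$ is empty for all but finitely many $k$, and by (b) it is compact for $k\ne0$. Choose $R$ with $\cosh R\ge4$ such that $r<R$ on $U\cap g^kU$ for all $k\ne0$. The function $t$ is bounded on $U$, so $\psi=\ell$ wherever $t$ is large and $\psi=0$ wherever $-t$ is large. It follows that
$$u(x)=\sum_{k\in\mathbb Z}\bigl(\psi(g^{-k}x)-\psi(g^{-k}o)\bigr)$$
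is a locally finite sum, that $u(gx)=u(x)+\ell$, and that $u$ is bounded on the set $0\le t\le\ell$. Thus $|u-t|\le K$ for some $K>0$. Where $r\ge R$, the function $u$ is locally $\frac14$-Lipschitz.

Let $\chi$ be $0$ on $[0,R]$, be $1$ on $[R+4K,\infty)$, and be linear in between. Define
$$f_0=(1-\chi(r))\,t+\chi(r)\,u,\qquad T=\{x:r(x)\le R+4K\}.$$
Where $r\le R$ we have $f_0=t$. Where $r\ge R$ the local Lipschitz constant of $f_0$ is at most $\frac14+K\cdot\frac1{4K}=\frac12$. So $f_0$ is $1$-Lipschitz, increases at unit speed along $A$, and has local Lipschitz constant less than $1$ off $A$. The difference $f_0-u$ is $g$-invariant and vanishes outside $T$.

\claim{There is a subgroup $G_1$ of finite index in $G$ such that every element $\gamma$ of $H=\langle G_1,g\rangle$ satisfies
$$
\begin{array}{lcl}
\gamma T\cap T\ne\emptyset&\Longrightarrow&\gamma\in\cyc,\\
\gamma U\cap T\ne\emptyset&\Longrightarrow&\gamma\in\cyc G_1,\\
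\gamma U\cap U\ne\emptyset&\Longrightarrow&\gamma\in G_1\cyc G_1.
\end{array}\eqno(*)
$$}
By (b) and proper discontinuity of $\cyc$, there is a compact neighborhood $N$ of $\Lambda$ in $\Hbar$ that misses $T$, and misses $g^kN$ and $g^kU$ for all $k\ne0$. Let $D$ be the closure of $\Hbar\setminus N$. It is compact and disjoint from $\Lambda$. Since $G$ is residually finite, it has a subgroup $G_1$ of finite index such that $aD\cap D=\emptyset$ for $1\ne a\in G_1$. Thus
$$aD\subset N\quad(1\ne a\in G_1),\qquad T\cup g^kN\cup g^kU\subset D\quad(k\ne0).$$
Write $\gamma\in H$ as a word
$$\gamma=g^{k_0}a_1g^{k_1}\cdots a_jg^{k_j}$$
with $1\ne a_i\in G_1$, and with $k_i\ne0$ for $0<i<j$. Applying the inclusions from right to left shows that $\gamma T\subset g^{k_0}N$ unless $\gamma\in\cyc$, and that $\gamma U\subset g^{k_0}N$ unless $\gamma\in\cyc G_1$. Since $g^{k_0}N$ misses $T$, the first two implications follow. If $\gamma\notin G_1\cyc G_1$, we may multiply it on the left by an element of $G_1$ to arrange that $k_0\ne0$. Then $g^{k_0}N$ misses $U$, which gives the third.

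\claim{The subgroup $H$ is quasiconvex.}
The set $D'=\Lambda\cup\bigcup_{1\ne a\in G_1}aD$ is compact and disjoint from $D$. So there is $b$ such that every geodesic from $D$ to $D'$ passes within $b$ of $o$. Let $w$ be an initial subword of $\gamma$ that ends just before or just after some $a_i$. By the inclusions above, one of the points $w^{-1}o$ and $w^{-1}\gamma o$ lies in $D$ and the other lies in $D'$. Hence the segment $[o,\gamma o]$ passes within $b$ of $wo$. List the points $wo$ in order, beginning with $o$ and ending with $\gamma o$. Consecutive points lie in a common $H$-translate of $A$ or of $U$, and these sets are convex. Therefore $[o,\gamma o]$ lies in the $b$-neighborhood of $H(A\cup U)$, which is within a bounded distance of $Ho$.

\claim{There is a subgroup $\Gamma'\supset H$ of finite index in $\Gamma$ such that $(*)$ holds for all $\gamma\in\Gamma'$.}
The quotients $T/\cyc$ and $U/G_1$ are compact. So the elements $\gamma\in\Gamma$ for which $\gamma(T\cup U)$ meets $T\cup U$ lie in finitely many double cosets $H\gamma_iH$. By separability we may choose $\Gamma'\supset H$ to omit every $\gamma_i$ that is not in $H$.

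\medskip
Now define
$$f(x)=\sum_{\gamma\in\Gamma'/G_1}\bigl(\psi(\gamma^{-1}x)-\psi(\gamma^{-1}o)\bigr)+\sum_{\gamma\in\Gamma'/\cyc}(f_0-u)(\gamma^{-1}x).$$
The families of closed sets $\gamma U$ and $\gamma T$ indexed by these cosets are locally finite, and a term of the first sum vanishes unless $\gamma U$ meets $[o,x]$. So both sums are locally finite. Reindexing shows that $f(\gamma x)-f(\gamma x')=f(x)-f(x')$ for $\gamma\in\Gamma'$, which gives (F1).

By the first line of $(*)$, the circle $A/\cyc$ embeds in $\HH^n/\Gamma'$. By the first two lines, $f-f_0$ is locally constant near $T$. Suppose a point lies in $\gamma U$ and in $\gamma'U$ for distinct cosets. By the third line $\gamma^{-1}\gamma'=ag^ka'$ with $a,a'\in G_1$ and $k\ne0$, so the point lies in $\gamma a(U\cap g^kU)\subset\gamma aT$. Hence $f$ is locally $\frac14$-Lipschitz outside $\Gamma'T$. Conditions (F2) and (F3) now follow from the properties of $f_0$.
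\end{proof}

\begin{proof}[Proof of \ref{virtual}]
We use two theorems about closed hyperbolic $3$-manifolds. The first, due to Agol \cite{Agol} and building on work of Wise, is that quasiconvex subgroups of $\Gamma$ are separable. The second is due to Kahn and Markovic \cite{KM}; see \cite[Theorem 1.1]{CF} for this form of it. Given two disjoint closed round discs in $\partial\HH^3$, there is a quasi-Fuchsian closed surface subgroup of $\Gamma$ whose limit circle separates them.

Let $g$ represent $c$, and define $A$, $\ell$ and $t$ as above. Apply the second theorem to the discs at infinity of the half-spaces $t\le0$ and $t\ge\ell/2$. This gives a quasiconvex subgroup $G$ whose limit circle $\Lambda$ separates $A^-$ from $A^+$ and lies in the annulus $0\le t\le\ell/2$. Since $g$ increases $t$ by $\ell$, condition (b) of \ref{calibrate} holds. Condition (a) holds after replacing $G$ by a subgroup of index at most $2$. The theorem follows from \ref{calibrate} and \ref{spun3}.
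\end{proof}

\begin{proof}[Proof of \ref{higher}]
For these manifolds, quasiconvex subgroups of $\Gamma$ are separable by Bergeron, Haglund and Wise \cite{BHW}. A hyperplane of $\HH^n$ that is rational for the quadratic form has cocompact stabilizer in $\Gamma$. Let $G$ be the subgroup of this stabilizer that preserves each side. Pairs of fixed points of elements of $\Gamma$ are dense in $\partial\HH^n\times\partial\HH^n$, so some $g\in\Gamma$ has its fixed points on opposite sides. After replacing $g$ by a large power, the hypotheses of \ref{calibrate} hold. By \ref{spun}, some finite cover $\HH^n/\Gamma'$ has an ideal cell decomposition spun about $A/\cyc$.

We subdivide by the method of \cite{LST}. The stabilizer in $\Gamma'$ of a vertex is cyclic, hence separable. So given two distinct vertices, there is a normal subgroup of finite index in $\Gamma'$ under which they are inequivalent. By (D1) there is a normal subgroup $\Gamma''$ of finite index such that no cell has two $\Gamma''$-equivalent vertices. Order the finitely many $\Gamma''$-orbits of vertices. Working upwards in dimension, triangulate each cell by coning from its first vertex over the faces that do not contain that vertex. The result is a $\Gamma''$-invariant triangulation, spun about the preimage of $A/\cyc$ in $\HH^n/\Gamma''$.
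\end{proof}

We turn to \ref{infinite}. From now on $M$ is an orientable $3$-manifold with at least two cusps. Use the upper half-space model, with $\infty$ a parabolic fixed point. Its stabilizer $\Gamma_\infty$ is a lattice of translations of $\CC$. The \emph{shadow} of a cell is the Euclidean convex hull of its vertices in $\CC$, which is the closure of its vertical projection.

Let $Z\subset\CC$ be a non-empty finite union of $\Gamma_\infty$-orbits. For each $w\in\CC$, take the convex hull of the points of $Z$ nearest to $w$. The two-dimensional sets obtained in this way are the \emph{Delaunay polygons} of $Z$, and they tile $\CC$. The vertices of each lie on a circle, so together with $\infty$ they span an ideal pyramid. We call an ideal cell decomposition of $M$ \emph{adapted to $Z$} if these pyramids are exactly the $3$-cells with a vertex at $\infty$, and no point of $Z$ lies in $\Gamma\infty$. The next lemma follows an argument of Gu\'eritaud and Schleimer \cite[\S4.1]{GS}, who treat the case in which $Z$ is a single orbit. It is the only place where the second cusp is used.

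\begin{lemma}\label{adapted}
There is an ideal cell decomposition of $M$ that is adapted to some $Z$.
\end{lemma}
\begin{proof}
For any $\Gamma$-invariant choice of horoballs at the parabolic fixed points, \cite{EP} gives an ideal cell decomposition. The vertex sets of its cells are the sets of centers of the horoballs at least signed distance from a point $x\in\HH^3$.

Start with a family of disjoint closed horoballs, and scale so that the one at $\infty$ has height $1$. Call those centered in $\Gamma\infty$ \emph{red} and the others \emph{blue}. There is $R$ such that every point outside the red horoballs is within $R$ of a blue one. Shrink the red horoballs by a distance $\tau>R$, and form the decomposition for the new family.

Suppose the shrunken horoball at $\infty$ is among those nearest to $x$. Every point of $\HH^3$ is within $\tau$ of the new family, so $x$ lies in the original horoball at $\infty$. All other shrunken red horoballs are then at distance more than $\tau$ from $x$, and are not among the nearest. Let $x$ lie at height $y$ above $w\in\CC$. Comparing signed distances, we find that every blue horoball, with center $z$ and Euclidean diameter $d$, satisfies
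$$y^2\ge d\,e^\tau-|w-z|^2,$$
with equality exactly when it is also among the nearest.

Let $d_0>d_1$ be the two largest values of $d$, and let $Z$ be the set of centers of the blue horoballs of diameter $d_0$. Choose $\rho$ so that every point of $\CC$ is within $\rho$ of $Z$. If $(d_0-d_1)e^\tau>\rho^2$, then the right side of the inequality is greatest precisely at the points of $Z$ nearest to $w$. So for large $\tau$ every $3$-cell with a vertex at $\infty$ is the pyramid over a Delaunay polygon of $Z$. The shadows of these cells cover $\CC$, so every Delaunay polygon occurs.
\end{proof}

Given a decomposition adapted to $Z$, let $E$ be the union of the pyramids with apex $\infty$. Its stabilizer is $\Gamma_\infty$. Distinct translates of $E$ have no $3$-cell in common, because $Z$ misses $\Gamma\infty$. Choose linear coordinates $\RR^4=\RR\times\CC\times\RR$ in which the rays of $\LC$ are spanned by
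$$p(z)=(1,z,|z|^2)\quad(z\in\CC),\qquad p(\infty)=(0,0,1).$$
The Delaunay polygons are the projections of the faces of the convex hull of the points $(z,|z|^2)$ with $z\in Z$. Hence $E$ is the convex hull of $Z\cup\{\infty\}$, and its two-dimensional faces are the bases of the pyramids.

Let $Q$ be a real quadratic form on $\CC=\RR^2$, and let $\omega:Z\longrightarrow\RR$ be $\Gamma_\infty$-invariant. The pair $(Q,\omega)$ defines a height $\eta$ on $E$ by
$$\eta(p(z))=Q(z)+\omega(z),\qquad\eta(p(\infty))=0.$$
Translation by $\mu\in\Gamma_\infty$ fixes $p(\infty)$ and takes $p(z)$ to $p(z+\mu)$. Since $Q(z+\mu)-Q(z)$ is affine in $z$, the translation changes $\eta$ only by a linear functional. Let $\Hcal(E)$ be the space of pairs $(Q,\omega)$, with $\omega$ taken modulo constants.

\begin{lemma}\label{periodic}
If $Q$ is positive definite, then the convex hulls of the contact sets of $\eta$ form a $\Gamma_\infty$-invariant, locally finite subdivision of $E$ into finitely many orbits of ideal polytopes. On each face of $E$ it induces the regular subdivision determined by the restriction of $\eta$.
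\end{lemma}
\begin{proof}
Invariance follows from the preceding paragraph. Choose $K$ with $|\omega|\le K$, and $\rho$ such that every point of $\CC$ is within $\rho$ of $Z$. A linear functional $\lambda$ with $\lambda(p(\infty))\le0$ satisfies $\lambda(p(z))=a(z)-\sigma|z|^2$, with $a$ affine and $\sigma\ge0$. Put
$$q(z)=\frac{Q(z)+\sigma|z|^2-a(z)}{1+\sigma}.$$
On $Z$ this differs from $(\eta-\lambda)(p(z))/(1+\sigma)$ by at most $K$. Its quadratic part lies between $\alpha|z|^2$ and $\beta|z|^2$, where $\alpha,\beta>0$ depend only on $Q$.

Suppose $z_0\in\CC$ is in the convex hull of the points of $Z$ where $\lambda=\eta$, and that $\lambda\le\eta$ at all points of $Z$ within $3\rho$ of $z_0$. By convexity $q(z_0)\le K$. Let $v$ be the gradient of $q$ at $z_0$. Move a distance $2\rho$ from $z_0$ in the direction of $-v$, or in any direction if $v=0$, and choose $z\in Z$ within $\rho$ of the resulting point. Then
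$$-K\le q(z)\le q(z_0)-\rho|v|+9\beta\rho^2.$$
This bounds $|v|$ above and $q(z_0)$ below. Hence there is $R\ge3\rho$, independent of $\lambda$ and $z_0$, such that $q>K$ outside the closed disc of radius $R$ about $z_0$. In particular $\lambda<\eta$ at all points of $Z$ outside this disc.

It follows that the shadows of the cells have diameter at most $2R$. So the cells are ideal polytopes, are locally finite, and form finitely many orbits. It also follows that the cells whose shadows contain $z_0$ are unchanged if $Z$ is replaced by a finite subset $Z_0$ containing all points of $Z$ in that disc. Given a point of $E$, a face of $E$, or a pair of cells, we may take $Z_0$ so large that these are respectively a point, a face, or two cells of the regular subdivision of the ideal polytope spanned by $Z_0\cup\{\infty\}$. The remaining assertions therefore follow from the corresponding facts for ideal polytopes.
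\end{proof}

\begin{proof}[Proof of \ref{infinite}]
By \ref{adapted} there is a decomposition adapted to some $Z$. Choose one for which $n_0=|Z/\Gamma_\infty|$ is least. Then subdivide it, without adding vertices, until no further subdivision is adapted to $Z$.

Regard $E$ and each of its translates as a single $3$-cell. Define compatible systems as in \ref{ge}, using $\Hcal(E)$ for this cell, and let $W$ be the vector space of such systems. By \ref{periodic}, every element of $W$ whose form $Q$ is positive definite determines an ideal cell decomposition of $M$.

\claim{The dimension of $W$ is at least $3$.}
The Delaunay polygons divide the torus $\CC/\Gamma_\infty$ into $n_0$ vertices, $n_1$ edges and $n_2$ faces, with $n_0-n_1+n_2=0$. We have $\dim\Hcal(E)=n_0+2$, and the faces of $E$ are to be counted modulo $\Gamma_\infty$. So the surplus of $E$ is
$$(n_0+2)-\tfrac12(2n_1-3n_2)=2+\tfrac12n_2>2.$$
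Every other $3$-cell has non-negative surplus.

\claim{An element of $W$ with $Q=0$ is zero.}
Suppose first that $\omega$ is not constant. Normalize it to have minimum $0$, and let $Z'\subsetneq Z$ be its zero set. The height $(|z|^2,0)$ agrees with a linear functional except at $\infty$, which is not a vertex of any face of $E$. Extended by zero on the other cells, it is therefore an element of $W$. Add a small multiple $\epsilon>0$ of it to the given element, and form the resulting decomposition of $M$.

The cells with a vertex at $\infty$ all lie in $E$, and come from functionals with $\sigma=0$. The other vertices of such a cell are thus the points of $Z$ that minimize $|z-w|^2+\omega(z)/\epsilon$, for some $w\in\CC$. Every $w$ is within a bounded distance of $Z'$. So when $\epsilon$ is small, the minimizers are exactly the points of $Z'$ nearest to $w$. The new decomposition is then adapted to $Z'$, contrary to the choice of $n_0$.

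Hence $\omega$ is constant, and the given element is zero on $E$ and on its faces. If it were non-zero on some other cell, it would give a strictly finer decomposition with the same pyramids. We have arranged that there is none.

\claim{There are infinitely many geometric ideal triangulations of $M$.}
Quadratic forms on $\RR^2$ make up a $3$-dimensional space, so by the last two claims every $Q$ comes from an element of $W$. Given a positive definite $Q$, form the corresponding decomposition, and use \ref{ge} to subdivide it into a geometric ideal triangulation $\mathcal T_Q$.

Let $u$ be the largest convex function on $\CC$ with $u\le Q+\omega$ on $Z$. It is piecewise affine, and its pieces are the shadows of the $3$-cells of the decomposition that have a vertex at $\infty$. By maximality, $u-Q$ is $\Gamma_\infty$-invariant. For each edge $e$ of these shadows, choose a non-zero linear form $\nu_e$ on $\RR^2$ that vanishes in the direction of $e$. The distributional Hessian of $u$ is a sum, over the edges, of non-negative multiples of $\nu_e^2$ times length measure on $e$. The Hessian of $u-Q$ has integral zero over $\CC/\Gamma_\infty$. Therefore
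$$Q=\sum_e c_e\,\nu_e^2,\qquad c_e\ge0,$$
where the sum is over orbits of edges. Each $e$ is the shadow of a $2$-cell with a vertex at $\infty$. That cell contains a triangle of $\mathcal T_Q$ with a vertex at $\infty$, whose shadow is parallel to $e$.

Suppose $M$ has only finitely many geometric ideal triangulations. Then the shadows of their triangles with a vertex at $\infty$ have only finitely many directions. So there are non-zero linear forms $\nu_1,\dots,\nu_j$ such that the closed convex cone generated by the $\nu_i^2$ contains every positive definite form. It then contains $\nu^2$ for every linear form $\nu\ne0$. Evaluating on $\ker\nu$ shows that $\nu$ is proportional to one of the $\nu_i$, which is absurd.
\end{proof}

\noindent
{\bf Remarks.} Theorem \ref{virtual} applies to the geodesics in Vol3 studied in \cite{FPS}, so the obstruction found there disappears for a suitable lift of degree one. A calibrated link can exist only when $H^1(M;\RR)\ne0$, and so our construction says nothing about Vol3 itself. We do not know whether every closed hyperbolic $3$-manifold with positive first Betti number contains a calibrated link.

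The proof of Theorem \ref{infinite} needs a convex neighborhood of one cusp whose remaining vertices lie in other cusps. For this reason the conjecture of \cite{FHH} remains open for manifolds with one cusp, including the sister of the figure-eight knot complement.

\end{document}
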